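\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\HH{\mathcal{H}}
\def\GG{\mathcal{G}}
\def\KK{\mathcal{K}}
\def\CC{\mathcal{C}}
\def\WW{\mathcal{W}}
\def\RR{\mathcal{R}}
\def\eps{\varepsilon}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\range}{Range}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{Sloped Height Functions on High-Dimensional Tori\\ are Typically Rough}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An integer-valued height function on the torus $\Z_n^d$ has slope $\theta$ if it gains $\lfloor\theta n\rfloor$ on each circuit in the last coordinate direction. In dimensions $d\ge3$ such functions are expected to stay close to a hyperplane. Adhikari, Gheissari and Peled recently proved this in infinite volume at low temperature. We show that it is false on the torus. For the solid-on-solid, discrete Gaussian and Lipschitz models at low temperature, in every dimension $d\ge3$ and for almost every $\theta$, the mean variance of the height is $n^{1-o(1)}$ and the deviation from the hyperplane is $n^{1/2+o(1)}$. These are the exponents of a random walk. The same holds for uniformly random homomorphisms on a decorated torus.

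The mechanism also has a consequence in infinite volume. The surface tension, although strictly convex, is flat to infinite order at almost every such slope. Its derivative is a devil's staircase whose increase is carried by a set of Hausdorff dimension zero.

The proofs rest on an energy-preserving transformation which interchanges two stacks of layers of different thickness.
\end{abstract}

\section{Introduction}

This paper concerns integer-valued height functions with a prescribed slope. Let $V:\Z\to[0,\infty]$ be even and convex, with $V(0)=0$ and $\beta:=V(1)\in(0,\infty)$. We consider two cases.
\begin{itemize}
\item In the \emph{finite case} $V$ is finite everywhere, and we put $I:=\R$. Examples are the solid-on-solid model $V(k)=\beta|k|$ and the discrete Gaussian model $V(k)=\beta k^2$.
\item In the \emph{Lipschitz case} $V(k)=\infty$ for $|k|\ge2$, and we put $I:=(-1,1)$.
\end{itemize}
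Given a slope $\theta\in I$ and an even integer $n$, let $m:=\lfloor\theta n\rfloor$ and consider the functions $f:\Z_n^{d-1}\times\Z\to\Z$ with
\[
f(x,j+n)=f(x,j)+m,\qquad f(0,0)=0 .
\]
The gradient of such a function is defined on the edges of the torus $\Z_n^d$. The \emph{random height function of slope $\theta$} is sampled with probability proportional to $e^{-\HH(f)}$, where $\HH(f):=\sum_e V(\nabla_e f)$ and $e$ runs over these edges. Its deviation from its mean,
\[
\tilde f(x,j):=f(x,j)-\tfrac mn\,j,
\]
is a function on the torus. We write $\range(\tilde f):=\max\tilde f-\min\tilde f$.

At slope zero and large $\beta$, a Peierls argument shows that $f$ has bounded variance in all dimensions $d\ge2$. Peled \cite{P} proved the much more delicate fact that uniformly random homomorphisms and Lipschitz functions are flat on high-dimensional tori. He asked for the size of the fluctuations when the boundary values of a box impose a slope along one axis \cite[Section 7, Question 5]{P}. Sheffield \cite[Section 10.2.2]{S} conjectured that integer-valued height functions with convex interactions are localized at every slope when $d\ge3$.

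Adhikari, Gheissari and Peled \cite{AGP} recently proved Sheffield's conjecture when two coordinates have zero slope and strong, even interactions. This covers the models above for large $\beta$. They obtain a Gibbs measure on $\Z^d$ whose distance from a hyperplane has exponential tails, and they construct it from the torus measures. By monotonicity, the fluctuations in a box of side $n$ with planar boundary values are then $O(\log n)$.

One would therefore expect $\tilde f$ to be flat. Our main result is that it is nearly as rough as a one-dimensional random walk. Write $\|t\|$ for the distance from $t$ to $\Z$, and call $\theta$ \emph{Diophantine} if $\|q\theta\|\ge cq^{-\tau}$ for some $c,\tau>0$ and all integers $q\ge1$. The remaining real numbers, namely the rationals and the Liouville numbers, form a set of Hausdorff dimension zero.

\begin{theorem}\label{main_thm}
For each $d\ge3$ there exists $\beta_0$ such that the following holds when $\beta\ge\beta_0$. If $\theta\in I$ is Diophantine then, as $n\to\infty$ through even integers,
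\[
\frac1{n^d}\sum_{v\in\Z_n^d}\var \tilde f(v)=n^{1-o(1)}
\qquad\text{and}\qquad
\frac{\log\range(\tilde f)}{\log n}\to\frac12\quad\text{in probability}.
\]
For every irrational $\theta\in I$, the same holds along a subsequence.
\end{theorem}

Thus the finite-volume form of the localization conjecture fails, in every dimension $d\ge3$, for the periodic boundary conditions commonly used to construct sloped states. In particular, the covariance of a sloped integer-valued height function on the torus need not be bounded by a multiple of the Green's function. No infrared bound or Brascamp--Lieb inequality of that form can hold at general slopes. The behavior also contrasts with two dimensions, where sloped surfaces are expected to have only logarithmic variance (see \cite{LL} for Ising interfaces).

The theorem applies to uniformly random homomorphisms after a bounded decoration of the torus. Let $G_{n,k}$ be obtained from $\Z_n^d$ by replacing each edge with $k$ internally disjoint paths of length two. Let $F$ be uniform among the integer-valued functions on the lift of $G_{n,k}$ which change by exactly one along each edge, vanish at the origin, and gain $2m$ on a circuit in the last direction. On the original vertices, $F/2$ is the Lipschitz model with $\beta=k\log2$. This gives the following.

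\begin{corollary}
If $d\ge3$, $k\ge k_0(d)$ and $\theta\in(-1,1)$ is Diophantine, then the restriction of $F/2$ to the original vertices satisfies the conclusions of Theorem~\ref{main_thm}.
\end{corollary}

Our second result concerns the infinite system. Let $Z_n(n,m)$ be the partition function of the model. The \emph{surface tension}
\begin{equation}\label{sigma_def}
\sigma(\theta):=-\lim_{n\to\infty}n^{-d}\log Z_n(n,\lfloor\theta n\rfloor)
\end{equation}
exists, and is finite and strictly convex on $I$, by the work of Sheffield \cite[Chapters 4, 6 and 8]{S}. Write $\sigma'$ for its right derivative.

\begin{theorem}\label{tension_thm}
Let $d\ge3$ and $\beta\ge\beta_0$. For every Diophantine $\theta\in I$ and every $A>0$,
\[
\sigma'(\theta+t)-\sigma'(\theta-t)=O(t^A)\qquad\text{as }t\downarrow0.
\]
Consequently $\sigma''=0$ almost everywhere, and the measure $d\sigma'$ is carried by the rational and Liouville numbers.
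\end{theorem}

So the stiffness of the surface in the direction of the slope vanishes to all orders at almost every slope.

We do not settle Sheffield's conjecture itself, which concerns the existence of infinite-volume Gibbs measures and is consistent with our results. Nor do we treat the uniform models of \cite{P} on the undecorated torus.

We close with some remarks on earlier work. The description of a sloped surface as a gas of interacting steps is discussed in \cite{BEF}. Devil's staircases are known for ground states of one-dimensional systems \cite{Au,BB}, and their appearance in crystal shapes was considered heuristically by Burkov \cite{Bu}. The closest rigorous work is \cite{AGP}. It proves that the layers are rigid, using reflection positivity in the manner of Shlosman and Vignaud \cite{SV}, and that in infinite volume their heights form a Sturmian sequence. Our Lemmas~\ref{chess_lem} and~\ref{balance_lem} are finite-volume counterparts of these two facts, and we prove them in the form we need. Swapping two configurations along a surface of agreement goes back to van den Berg \cite{vdB} and Sheffield \cite{S}. Extracting a random walk from commuting sign changes follows the treatment of long thin tori in \cite[Section 6]{P}. The new ingredient is the interchange of stacks of \emph{different} thickness, which turns the irrationality of the slope into fluctuations.

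\section{Results and discussion}

\subsection{Definitions}

Put $\Lambda:=\Z_n^{d-1}$, $N:=n^{d-1}$, $\theta_n:=m/n$ and
\[
\ell:=\lceil(d+3)\log n\rceil .
\]
\emph{Layer $j$} is the set $\Lambda\times\{j\}$. We assume throughout that $n$ is large. The constants $C,c>0$ may depend on $d$, $V$ and $\theta$, whereas $C_d,c_d$ and $\beta_0$ depend on $d$ only. The law of the gradient of $f$ is invariant under the symmetries of $\Lambda$ and under translations of the last coordinate. In particular $\E\tilde f(v)=0$ for all $v$.

A \emph{slab} is a function $u:\Lambda\times\{0,\dots,\ell\}\to\Z$ with $u(0,0)=0$. The \emph{window} of $f$ at $a$ is the slab $u(x,t):=f(x,a+t)-f(0,a)$. Two slabs are \emph{matched} if the set where they differ contains no nearest-neighbor path from layer $0$ to layer $\ell$.

\subsection{Layers and height}

The following theorem contains everything we need to know about a typical height function.

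\begin{theorem}\label{layer_thm}
Let $d\ge3$, $\beta\ge\beta_0$ and $\theta\in I$. There is a translation-invariant event $\GG$, depending on the gradient of $f$, with $\P(\GG)\ge1-C/n$ and the following properties.
\begin{enumerate}
\item On $\GG$, each layer $j$ has a \emph{dominant height} $H_j$, which $f$ takes on at least $0.99N$ of its vertices.
\end{enumerate}
Call $w(a):=(H_{a+t}-H_a)_{t=1}^{\ell}$ the \emph{word} at $a$, and call $a$ \emph{anchored} if $f(0,a)=H_a$.
\begin{enumerate}
\item[2.] On $\GG$, two windows which share no layer of the torus are matched whenever they are at anchored positions and have the same word. If $f'$ is an independent copy of $f$ then, outside an event of probability $C/n$, the same is true for any window of $f$ and any window of $f'$.
\item[3.] For each $\delta>0$ and all large $n$ there is a set $\WW$ of at most $n^\delta$ words such that $\P(\GG\cap\{w(0)\in\WW\})\ge0.98$.
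\end{enumerate}
\end{theorem}

From it we derive a lower bound which is valid at every slope.

\begin{theorem}\label{lower_thm}
Let $d\ge3$, $\beta\ge\beta_0$, $\theta\in I$ and $0<\delta<\frac1{10}$. For all large $n$, every integer $T\in[10n^{2\delta},20n^{2\delta}]$ and every $x\in\Lambda$,
\[
\frac1n\sum_{j=0}^{n-1}\var f(x,j)\ge c\,\eta^2n^{1-6\delta},
\qquad\text{where}\qquad \eta:=\min_{1\le q\le T}\|q\theta_n\| .
\]
\end{theorem}

\subsection{Proof sketch and reader's guide}

At low temperature each layer is almost constant, and $f$ is essentially described by the sequence $(H_j)$. Layers at distance $r$ interact with a strength of order $e^{-cr}$ per unit area. In infinite volume the area is infinite. Every one of these interactions then matters, and together they force $(H_j)$ to be Sturmian. On the torus the area is only $N$, so layers more than $\ell$ apart do not interact.

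Consider two stacks of layers which begin with the same word and end with the same word. They can be interchanged at no cost. Suppose their thicknesses differ by $q\ne0$ and their rises differ by $p$. The interchange then moves $\tilde f$, on the layers lying between the two stacks, by $p-\theta_nq$. This is at least $\|q\theta_n\|$ in absolute value. Since there are only $n^{o(1)}$ typical words, one finds $n^{1-o(1)}$ disjoint pairs of such stacks. Interchanging them independently produces a random walk. Interchanging many of them in the same direction changes the slope at almost no cost, and this gives Theorem~\ref{tension_thm}.

Section~\ref{prelim_sec} collects consequences of convexity. Section~\ref{layer_sec} proves Theorem~\ref{layer_thm}. Section~\ref{exchange_sec} defines the interchange and proves Theorems~\ref{lower_thm} and~\ref{main_thm}. Section~\ref{tension_sec} proves Theorem~\ref{tension_thm}, and Section~\ref{open_sec} lists open questions.

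\section{Preliminaries}\label{prelim_sec}

We use the four functions theorem of Ahlswede and Daykin \cite{AD}. If $\alpha_1,\dots,\alpha_4\ge0$ are functions on $\Z^k$ with $\alpha_1(g)\alpha_2(g')\le\alpha_3(g\vee g')\alpha_4(g\wedge g')$ for all $g,g'$, then $\sum\alpha_1\sum\alpha_2\le\sum\alpha_3\sum\alpha_4$. By convexity, $\HH(g\vee g')+\HH(g\wedge g')\le\HH(g)+\HH(g')$. In particular, conditional laws of $f$ are stochastically increasing in the values on which we condition.

\medskip\noindent{\bf Swapping.} Let $u\ge u'$ be functions of finite energy on a finite graph. For an edge $e=\{v,w\}$ put
\[
\kappa_e:=V(u_v-u'_w)+V(u'_v-u_w)-V(u_v-u_w)-V(u'_v-u'_w)\in[0,\infty].
\]
This vanishes if $u=u'$ at an endpoint of $e$. The pairs $(g,g')$ with $g\vee g'=u$ and $g\wedge g'=u'$ are indexed by the signs $s_v$ of $g_v-g'_v$ on the set $\{u>u'\}$. Their weights are
\begin{equation}\label{swap_eq}
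e^{-\HH(g)-\HH(g')}=e^{-\HH(u)-\HH(u')}\prod_{e=\{v,w\}:\,\kappa_e>0}\Big(e^{-\kappa_e}+(1-e^{-\kappa_e})1_{s_v=s_w}\Big).
\end{equation}
Expanding the product gives a non-negative combination, over edge sets $\omega$, of the indicators that $s_v=s_w$ for all $\{v,w\}\in\omega$. These conditions are linear equations over $\Z/2\Z$. We shall use the fact that \emph{an inhomogeneous linear system has either no solution or as many as the homogeneous one}. This is Sheffield's cluster swapping \cite[Chapter 8]{S}.

\begin{lemma}\label{swap_lem}
Let $\Gamma$ be a finite connected graph and $\CC$ a proper subset of its vertices. For a function $\xi$ on the remaining vertices, let $Z_\Gamma(\xi)$ be the sum of $e^{-\HH}$ over its extensions to $\CC$. Then
\[
Z_\Gamma(\xi)Z_\Gamma(\xi')\le Z_\Gamma(\xi\vee\xi')Z_\Gamma(\xi\wedge\xi').
\]
The inequality is strict if $\xi\vee\xi'$ and $\xi\wedge\xi'$ have finite-energy extensions $u\ge u'$ for which some path of edges with $\kappa_e>0$ joins a vertex where $\xi>\xi'$ to a vertex where $\xi<\xi'$.
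\end{lemma}
\begin{proof}
Group the pairs of extensions on both sides by their maximum and minimum, and expand \eqref{swap_eq}. On the right-hand side all signs outside $\CC$ are prescribed to be $+$, so the systems are homogeneous. This gives the inequality. Under the last hypothesis, the term $\omega=\{e:\kappa_e>0\}$ has a positive coefficient, and its system has no solution on the left-hand side.
\end{proof}

\noindent{\bf A priori bounds.} A log-concave integer-valued random variable $X$ satisfies the standard estimates
\begin{equation}\label{logconcave_eq}
\max_k\P(X=k)\le\frac{C}{\sqrt{\var X}},\qquad \P\big(|X|\ge t(1+\E|X|)\big)\le Ce^{-ct}.
\end{equation}

\begin{lemma}\label{apriori_lem}
\begin{enumerate}
\item[(a)] $\E|\nabla_ef|\le C$ for every edge $e$. This holds on tori with arbitrary side lengths, uniformly for slopes in a compact subset of $I$.
\item[(b)] The law of $f(v)-f(w)$ is log-concave.
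\item[(c)] $\var\tilde f(v)\le Cn$ for all $v$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $\mathsf v$ be the number of vertices of the torus. Rounding down the linear function shows that the partition function is at least $e^{-C\mathsf v}$. Summing over the gradients on a spanning tree gives $\sum_fe^{-\HH(f)/2}\le e^{C\mathsf v}$. Hence $\E\HH\le C\mathsf v$ by Jensen's inequality. Now use translation invariance and $V(k)\ge\beta|k|$.

(b) Let $p$ be the law in question and let $b\ge a+2$. If the values at $(w,v)$ of two functions are $(0,b)$ and $(1,a+1)$, then those of their maximum and minimum are $(1,b)$ and $(0,a+1)$. The four functions theorem gives $p(b)p(a)\le p(b-1)p(a+1)$.

(c) This is the martingale argument of \cite{CEP}. Reveal $f$ along a path $v_0,v_1,\dots$ of at most $dn$ edges from the origin to $v$. By monotonicity and invariance under adding constants, $\E[f(v)\mid f(v_0),\dots,f(v_i)]$ is a $1$-Lipschitz function of $f(v_i)$. The $i$-th martingale increment therefore has variance at most $\E(f(v_i)-f(v_{i-1}))^2$. This is bounded by (a), (b) and \eqref{logconcave_eq}.
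\end{proof}

\section{Proof of the Layer Theorem}\label{layer_sec}

\subsection{A chessboard bound}

A \emph{cell} is a pair $(x,j)\in\Lambda\times\Z_n$. It is \emph{bad} if $f(\cdot,j)$ is not constant on the cube $x+\{0,1\}^{d-1}$.

\begin{lemma}\label{chess_lem}
For large $\beta$ and every set $E$ of cells,
\[
\P(\text{all cells of $E$ are bad})\le\eps^{|E|},\qquad\text{where }\eps:=C_de^{-c_d\beta}.
\]
\end{lemma}
\begin{proof}
Consider a reflection of $\Lambda$ through a pair of antipodal coordinate hyperplanes of vertices. Given the heights above these hyperplanes, the two halves of the torus are independent and are mirror images of each other in law. So the measure is reflection positive.

For an event $A$ depending on the gradients in $\{0,1\}^{d-1}\times\Z$, let $A_x$ be its image under the reflections which take this cube to $x+\{0,1\}^{d-1}$. Put $\|A\|:=\P(\bigcap_{x\in\Lambda}A_x)^{1/N}$. The chessboard estimate states that $\P(\bigcap_xA^{(x)}_x)\le\prod_x\|A^{(x)}\|$ for any such events $A^{(x)}$, and that $\|\cdot\|$ is countably subadditive (see \cite{FILS} and \cite[Section 5]{Bi}). It thus suffices to show, for non-empty $J\subseteq\Z_n$, that the event $A^J$ that the cells $(0,j)$, $j\in J$, are all bad satisfies $\|A^J\|\le\eps^{|J|}$.

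Among the indices $j$ with $(0,j)$ bad, consider the maximal cyclic runs which meet $J$, and let $\RR$ be their union. For $j\in\RR$, let $p_j$ be the restriction of $f(\cdot,j)-f(0,j)$ to $\{0,1\}^{d-1}$. We split $A^J$ according to $\RR$ and the non-constant patterns $p_j$. Let $A$ be one of the parts.

On $\bigcap_xA_x$, every layer adjacent to a run is constant, and
\[
f(x,j)=f(0,j)+p_j(x\bmod2)\qquad(j\in\RR).
\]
The edges within layer $j\in\RR$ carry energy $Ne(p_j)$, where $e(p):=2^{2-d}\sum V(\nabla p)$ and the sum is over the edges of the cube.

For each run, choose $z\in\{0,1\}^{d-1}$ to minimize the energy of those edges of the column $\{z\}\times\Z_n$ which meet the run. Replace $f(x,j)$ by $f(z,j)$ for all $x\in\Lambda$ and all $j$ in the run. The adjacent layers are constant, so the energy of the edges between layers does not increase. This is also true if $\RR=\Z_n$, when there are no adjacent layers. The total energy therefore drops by at least $N\sum_{j\in\RR}e(p_j)$. Modulo constants, $f$ is determined by the new function and the chosen points $z$. Hence
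\[
\|A\|\le\Big(2^{(d-1)|\RR|}e^{-N\sum_{j\in\RR}e(p_j)}\Big)^{1/N}\le\prod_{j\in\RR}2e^{-e(p_j)}.
\]

Since $V(k)\ge\beta|k|$, summing along a spanning tree of the cube shows that $\eps_0:=\sum_p2e^{-e(p)}\le C_de^{-c_d\beta}$, the sum being over non-constant patterns. The set $\RR$ is described by attaching to each $j\in J$ two intervals, one on each side, so that these intervals partition $\RR\setminus J$. Thus $\|A^J\|\le\eps_0^{|J|}(1-\eps_0)^{-2|J|}$.
\end{proof}

\subsection{Dominant heights and matching}

A \emph{cluster} is a connected component of the bad cells of one layer, where cells at $\ell^\infty$-distance one are adjacent. The \emph{hull} of a cluster with $s$ cells consists of the vertices of its layer within $\ell^\infty$-distance $s$ of one of its cells. It lies in a box of side $3s$. Let $\GG$ be the event that the following three conditions hold.
\begin{enumerate}
\item[(G1)] Every cluster has at most $\ell$ cells.
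\item[(G2)] In each layer the hulls cover at most $N/100$ vertices.
\item[(G3)] Take any two windows which share no layer, and superimpose them on $\Lambda\times\{0,\dots,\ell\}$. There is no sequence of $\ell$ distinct clusters, each from one of the two windows, in which consecutive hulls are at distance at most one.
\end{enumerate}

We first bound the probability that $\GG$ fails. We choose $\beta_0$ so that $\eps$ is sufficiently small in terms of $d$. A given cell lies in at most $C_d^s$ connected sets of $s$ cells. By Lemma~\ref{chess_lem}, (G1) fails with probability at most $n^d(C_d\eps)^\ell\le1/n$.

For (G2), fix a layer and let $Y$ be the total size of the hulls of its clusters with at most $\ell$ cells. Put $\lambda:=(3\ell)^{1-d}$. Then $e^{\lambda Y}\le\prod_\KK(1+2\lambda(3|\KK|)^{d-1})$, the product being over these clusters. Distinct clusters are disjoint, so expanding the product and applying Lemma~\ref{chess_lem} gives
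\[
\E e^{\lambda Y}\le\exp\Big(2\lambda N\sum_{s\ge1}(3s)^{d-1}(C_d\eps)^s\Big)\le e^{\lambda N/200}.
\]
Thus $\P(Y>N/100)\le e^{-\lambda N/200}$, and we may sum over the $n$ layers.

For (G3), there are at most $n^2$ pairs of windows. Suppose the clusters have sizes $s_1,\dots,s_\ell$. There are at most $n^dC_d^{s_1}$ choices for the first cluster. Given the $i$-th, there are at most $C_d^{s_i+s_{i+1}}$ choices for the next. The clusters are disjoint sets of cells, so (G3) fails with probability at most
\[
n^{d+2}\Big(\sum_{s\ge1}(C_d\eps)^s\Big)^{\ell}\le n^{d+2}e^{-\ell}\le\frac1n .
\]
The same computation applies to one window from each of two independent copies.

\begin{proof}[Proof of parts 1 and 2 of Theorem~\ref{layer_thm}]
Assume $\GG$ and fix a layer. If an edge of the layer has non-zero gradient, then all cubes containing it are bad and belong to one cluster. So the gradient in the layer is a sum of $1$-forms $\omega_\KK$, one for each cluster $\KK$. Every unit square lies in a cube, hence each $\omega_\KK$ is closed.

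The form $\omega_\KK$ is supported in the box of radius $|\KK|\le\ell$ around any cell of $\KK$. The complement of a box in $\Z^{d-1}$ is connected, since $d-1\ge2$. Therefore $\omega_\KK$ is the gradient of a function which vanishes outside the hull of $\KK$. It follows that $f$ is constant on the part of the layer outside all hulls. Together with (G2), this proves part 1.

Two windows at anchored positions with the same word can differ only on the superimposed hulls. A path from bottom to top within these hulls would give a chain of at least $\ell+1$ distinct clusters, because each hull lies in a single layer. This contradicts (G3), and part 2 follows.
\end{proof}

\subsection{The number of words}

\begin{lemma}\label{balance_lem}
For each fixed $r\ge1$ there are integers $k_r=k_r(n)$ such that
\[
\P\big(\GG\cap\{H_r-H_0\notin\{k_r,k_r+1\}\}\big)\to0 .
\]
\end{lemma}
\begin{proof}
On $\GG$, at least half of the points $x\in\Lambda$ satisfy $f(x,r)-f(x,0)=H_r-H_0$. By Lemma~\ref{apriori_lem}(a),
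\begin{equation}\label{H_moment}
\E\big[|H_r-H_0|\,1_\GG\big]\le Cr .
\end{equation}
Put $E_k:=\GG\cap\{H_r-H_0=k\}$. If the lemma fails then, by tightness, there are $p>0$ and integers $k\ge k'+2$ such that $\P(E_k),\P(E_{k'})\ge p$ for infinitely many $n$. We derive a contradiction.

\medskip\noindent{\bf Step 1: test regions.} Let $R\ge4r$ be a large integer. For $x\in\Lambda$ we define a set $\CC_x$, and what it means for $x$ to be \emph{tame}.
\begin{itemize}
\item In the finite case, $\CC_x:=\{x+e_1\}\times\{0,\dots,r\}$. The point $x$ is tame if $|f(v)-f(x,0)|\le R$ for all $v\notin\CC_x$ adjacent to $\CC_x$.
\item In the Lipschitz case, $\CC_x:=\{y:\|y-x\|_1<R\}\times\{1,\dots,r-1\}$. The point $x$ is tame if $|f(y,0)-f(x,0)|\le R-2r$ whenever $\|y-x\|_1=R$.
\end{itemize}
Let $\Gamma_x$ be the graph formed by the edges meeting $\CC_x$ and the edges of the path $\{x\}\times\{0,\dots,r\}$.

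The probability that $x$ is not tame tends to $0$ as $R\to\infty$, uniformly in $n$. In the finite case this follows from Lemma~\ref{apriori_lem}(a). In the Lipschitz case, fix a shortest path from $x$ to each $y$. If the condition fails at $y$, this path contains at least $R/4$ bad cells. So the probability is at most $(2R+1)^{d-1}2^{R+1}\eps^{R/4}$. Fix $R$ for which it is at most $p/100$.

Choose a set $X\subseteq\Lambda$ of $\lfloor n/3R\rfloor^{d-1}$ points, containing $0$, at mutual $\ell^\infty$-distances at least $3R$. Call $x$ \emph{$k$-suitable} if it is tame, $f(x,0)=0$ and $f(x,r)=k$. Let $A_k$ be the event that at least two thirds of the points of $X$ are $k$-suitable. It depends only on the values of $f$ outside $\bigcup_{x\in X}\CC_x$.

The event $E_k$ is invariant under translations of $\Lambda$. So, given $E_k$, any fixed vertex differs from the dominant height of its layer with probability at most $0.01$. We apply this to $(0,0)$, $(x,0)$ and $(x,r)$, and find that $x$ fails to be $k$-suitable with conditional probability at most $0.04$. By Markov's inequality $\P(A_k)\ge p/2$. Likewise $\P(A_{k'})\ge p/2$.

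\medskip\noindent{\bf Step 2: a strict inequality in each region.} Let $f$ and $f'$ have finite energy, and let $x$ be $k$-suitable for $f$ and $k'$-suitable for $f'$. Let $\xi$ and $\xi'$ be the restrictions of $f$ and $f'+1$ to the vertices of $\Gamma_x$ outside $\CC_x$. Then $\xi<\xi'$ at $(x,0)$ and $\xi>\xi'$ at $(x,r)$. We claim that the inequality of Lemma~\ref{swap_lem} is strict.

In the finite case, take $u=M$ and $u'=-M$ on $\CC_x$, with $M$ large. An edge inside $\CC_x$ has $\kappa_e=2V(2M)>0$. Consider the edge joining $\CC_x$ to $(x,0)$ or to $(x,r)$, where $u$ and $u'$ have values $a>a'$. It has
\[
\kappa_e=[V(M-a')-V(M-a)]+[V(M+a)-V(M+a')]>0 .
\]
These edges form the required path.

In the Lipschitz case, $\beta>0$ implies that $\kappa_e>0$ whenever $u>u'$ at both ends of $e$. Put
\[
u':=f\wedge(f'+1),\qquad u^0:=f\vee(f'+1),\qquad \psi(y,t):=u'(x,t)+1-\|y-x\|_1 ,
\]
and let $u:=u^0\vee\psi$ on $\Gamma_x$. This function is $1$-Lipschitz, and $u>u'$ along $\{x\}\times\{0,\dots,r\}$. It remains to check that $u^0\ge\psi$ outside $\CC_x$. In layers $0$ and $r$ this holds because $u^0$ is $1$-Lipschitz and exceeds $u'$ at $x$. If $\|y-x\|_1=R$, then tameness and $u'(x,t)\le r$ give
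\[
u^0(y,t)\ge f'(y,0)+1-r\ge r+1-R\ge\psi(y,t).
\]
This proves the claim.

Only finitely many pairs $(\xi,\xi')$ can occur, up to translation. Hence there is $\gamma<1$, independent of $n$, such that all of them satisfy
\begin{equation}\label{gain_eq}
Z_{\Gamma_x}(\xi)Z_{\Gamma_x}(\xi')\le\gamma\,Z_{\Gamma_x}(\xi\vee\xi')Z_{\Gamma_x}(\xi\wedge\xi').
\end{equation}

\medskip\noindent{\bf Step 3: conclusion.} For a configuration $\zeta$ outside $\bigcup_{x\in X}\CC_x$, let $W(\zeta)$ be the sum of $e^{-\HH}$ over its extensions. It is the product of the $Z_{\Gamma_x}$ and the weights of the remaining edges. If $\zeta\in A_k$ and $\zeta'-1\in A_{k'}$, then at least a third of the points of $X$ are suitable for both. By \eqref{gain_eq} and Lemma~\ref{swap_lem},
\[
W(\zeta)W(\zeta')\le\gamma^{|X|/3}\,W(\zeta\vee\zeta')W(\zeta\wedge\zeta').
\]
At the origin, $\zeta\vee\zeta'$ equals $1$ and $\zeta\wedge\zeta'$ equals $0$. The four functions theorem therefore gives $\P(A_k)\P(A_{k'})\le\gamma^{|X|/3}$. The right-hand side tends to $0$, contradicting Step 1.
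\end{proof}

\begin{proof}[Proof of part 3 of Theorem~\ref{layer_thm}]
Fix $r\ge2$. Call a block $(H_a,\dots,H_{a+r})$ \emph{balanced} if $H_t-H_s\in\{k_{t-s},k_{t-s}+1\}$ for all $a\le s<t\le a+r$. As for Sturmian words \cite{MH}, there are at most $r+1$ balanced blocks modulo constants. Indeed, normalize two of them to start at $0$. Their difference vanishes at the start and has oscillation at most one, so it does not change sign. Thus the balanced blocks are totally ordered, and each of their $r$ entries has only two possible values.

Divide the $\ell$ increments of $w(0)$ into $\lfloor\ell/r\rfloor$ blocks and a remainder. By Lemma~\ref{balance_lem}, \eqref{H_moment} and Markov's inequality, there is a constant $C_1$, independent of $r$, such that for large $n$ the following all hold with probability at least $0.98$:
\begin{itemize}
\item the event $\GG$ occurs;
\item at most $\ell/r$ increments lie outside the balanced blocks;
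\item the absolute values of the increments sum to at most $C_1\ell$.
\end{itemize}
To specify such a word, we say which blocks are balanced, which balanced blocks they are, and what the other increments are. The number of possibilities is at most
\[
2^{\ell/r}(r+1)^{\ell/r}\big(2e(C_1r+1)\big)^{\ell/r}\le\exp\Big(\frac{C\ell\log r}r\Big).
\]
For large $r$ this is at most $n^\delta$.
\end{proof}

\section{Height and Range}\label{exchange_sec}

\subsection{The interchange}

Let $u$ and $v$ be matched slabs. Let $U$ be the union of those components of $\{u\ne v\}$ which meet the top layer. Then $U$ avoids the bottom layer. Define $(\hat u,\hat v)$ by exchanging the values of $u$ and $v$ on $U$. This operation has the following properties.
\begin{itemize}
\item The slab $\hat u$ has the bottom layer of $u$ and the top layer of $v$, and vice versa for $\hat v$.
\item The total energy of the pair is unchanged, edge by edge. Indeed, if an edge has exactly one endpoint in $U$, then $u=v$ at the other endpoint.
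\item The set $\{u\ne v\}$ is unchanged. So the operation is an involution on matched pairs, and it commutes with reversing the order of the pair.
\end{itemize}

A \emph{stack} with parameters $(a,r)$ is the part of $f$ in the layers $a,\dots,a+2\ell+r$, taken modulo constants. We write it as a concatenation $u_1\,g\,u_2$. Here $u_1$ and $u_2$ are the windows at $a$ and $a+\ell+r$, and $g$ is the piece of thickness $r$ between them. Consecutive pieces share a layer, and constants are added to make them fit. The \emph{rise} of a piece is the increase of $f(0,\cdot)$ across it.

Let $A=u_1\,g\,u_2$ and $B=v_1\,g'\,v_2$ be disjoint stacks whose middle pieces have thicknesses $r$ and $r'$. Call them \emph{compatible} if $r\ne r'$, the slabs $u_1,v_1$ are matched, and the slabs $u_2,v_2$ are matched. Their \emph{interchange} replaces them by
\begin{equation}\label{interchange_eq}
\hat A:=\hat u_1\,g'\,\hat v_2\qquad\text{and}\qquad\hat B:=\hat v_1\,g\,\hat u_2 .
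\end{equation}
The pieces fit together, and $\hat A$ has the same first and last layers as $A$, modulo constants. The same is true of $\hat B$ and $B$. The rise of $\hat u_i$ is that of $v_i$, and the rise of $\hat v_i$ is that of $u_i$. So the total thickness, the total rise and the total energy of the two stacks are preserved. The new stacks are again compatible, and interchanging them restores $A$ and $B$.

In passing from $A$ to $\hat A$, the thickness changes by $q=r'-r\ne0$ and the rise changes by an integer $p$. The \emph{displacement} of the interchange is $\Delta:=p-\theta_nq$. If $1\le r,r'\le T$, then
\begin{equation}\label{displacement_eq}
|\Delta|\ge\|q\theta_n\|\ge\eta .
\end{equation}

\subsection{Proof of Theorem~\ref{lower_thm}}

Put $\rho:=n^{-2\delta}$ and $K:=\lfloor n/32T\rfloor$. We enlarge the probability space by \emph{marks}, which are independent of $f$ and of each other:
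\begin{itemize}
\item an observation layer $o$, uniform in $\{0,\dots,n-1\}$;
\item for $1\le i\le K$, positions $a_i,b_i$ uniform in $\Z_n$ and thicknesses $r_i,r_i'$ uniform in $\{1,\dots,T\}$.
\end{itemize}
Let $A_i$ and $B_i$ be the stacks with parameters $(a_i,r_i)$ and $(b_i,r'_i)$. Each occupies at most $2T$ layers. Call the index $i$ \emph{active} if
\begin{enumerate}
\item[(i)] $A_i$ lies in the layers $1,\dots,o-1$ and $B_i$ lies in the layers $o+1,\dots,n-1$;
\item[(ii)] $A_i$ and $B_i$ share no layer with any of the other stacks;
\item[(iii)] $A_i$ and $B_i$ are compatible.
\end{enumerate}
Let $M$ be the number of active indices.

For an active $i$, the \emph{flip} of $i$ performs the interchange \eqref{interchange_eq} and exchanges $r_i$ with $r'_i$. The layers between $A_i$ and $B_i$ are moved rigidly, by $q$ in position and by $p$ in height. The marks in these layers, including $o$, move with them, and so does $b_i$. The layers before $A_i$ and after $B_i$ stay in place. The result is again a height function of slope $\theta$ together with a set of marks, and it has the same probability as before.

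By (ii), every other stack is carried along intact, and all disjointness and order relations are preserved. So the set of active indices does not change. The flips are commuting involutions, and the flip of $i$ changes $\tilde f(x,o)$ by a displacement $\Delta_i$ which depends only on $A_i$ and $B_i$.

The probability space is thus partitioned into orbits. An orbit with $M$ active indices has $2^M$ equally likely elements. On it, $\tilde f(x,o)$ is a constant plus $\frac12\sum_i\pm\Delta_i$, with independent uniform signs. By \eqref{displacement_eq},
\begin{equation}\label{variance_eq}
\frac1n\sum_{j=0}^{n-1}\var f(x,j)=\E\,\tilde f(x,o)^2\ge\frac{\eta^2}4\,\E M .
\end{equation}

It remains to bound $\E M$ from below. Let $\WW$ be given by Theorem~\ref{layer_thm}. Call a stack \emph{regular} if $\GG$ holds and both of its windows are at anchored positions and have words in $\WW$. By Theorem~\ref{layer_thm} and translation invariance, $A_1$ is regular with probability at least $0.94$. The \emph{type} of a regular stack is its pair of words, so there are at most $1/\rho$ types.

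Given $f$, the stacks $A_1$ and $B_1$ are independent and identically distributed. By the Cauchy--Schwarz and Jensen inequalities, they are regular and of the same type with probability at least $0.94^2\rho\ge0.8\rho$. The event $r_1=r'_1$ has probability $1/T\le0.1\rho$. The event that $a_1$ and $b_1$ are within cyclic distance $\rho n/10$ has probability at most $0.3\rho$. Since $T=o(\rho n)$, part 2 of Theorem~\ref{layer_thm} shows that
\[
\P\big(A_1\text{ and }B_1\text{ are compatible and }\operatorname{dist}(a_1,b_1)>\rho n/10\big)\ge0.4\rho .
\]

This event is invariant under translating $f$, $a_1$ and $b_1$ together. Given the event and $(b_1-a_1,r_1,r_1')$, the position $a_1$ is therefore uniform, and $o$ is uniform and independent of it. Both gaps between the two stacks contain at least $\rho n/20$ layers, and one of them contains at least $n/4$. So (i) holds with conditional probability at least $\rho/80$.

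Finally, each of the other $2K-2$ stacks meets $A_1\cup B_1$ with conditional probability at most $8T/n$. So (ii) holds with conditional probability at least $\frac12$. Altogether
\[
\E M\ge K\rho^2/400\ge cn^{1-6\delta},
\]
and the theorem follows from \eqref{variance_eq}. \qed

\subsection{Proof of Theorem~\ref{main_thm}}

Suppose $\|q\theta\|\ge cq^{-\tau}$ for all $q\ge1$. Since $|\theta-\theta_n|\le1/n$, for small $\delta$ we have
\begin{equation}\label{eta_eq}
\eta\ge cT^{-\tau}-T/n\ge cn^{-2\tau\delta}.
\end{equation}
Theorem~\ref{lower_thm} shows that the mean variance is at least $cn^{1-(4\tau+6)\delta}$. As $\delta$ is arbitrary, this and Lemma~\ref{apriori_lem}(c) prove the first assertion.

In particular, some vertex $v$ has $\var\tilde f(v)=n^{1-o(1)}$. Fix $\gamma>0$. By Lemma~\ref{apriori_lem}(b) and the first bound in \eqref{logconcave_eq}, $|\tilde f(v)|\ge n^{1/2-\gamma}$ with probability tending to one. Since $\tilde f$ vanishes at the origin, the range is at least as large. Conversely, Lemma~\ref{apriori_lem}(c), the second bound in \eqref{logconcave_eq} and a union bound give $\max|\tilde f|\le C\sqrt n\log n$ with probability tending to one.

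Now let $\theta$ be any irrational number, and let $q^*$ be a large denominator of one of its continued fraction convergents. Then $\|q\theta\|\ge1/(2q^*)$ for $1\le q<q^*$. Take $T=q^*-1$, and choose an even $n$ with $10n^{2\delta}\le T\le20n^{2\delta}$. Then \eqref{eta_eq} holds with $\tau=1$. Letting $\delta\to0$ slowly as $q^*\to\infty$ gives the required subsequence. \qed

\section{Surface Tension}\label{tension_sec}

Let $Z_n(L,m')$ be the partition function of the model on the torus $\Lambda\times\Z_L$ whose functions gain $m'$ on a circuit in the last direction. We first compare it with the limit \eqref{sigma_def}.

\begin{lemma}\label{finite_size_lem}
Uniformly for $n/2\le L\le2n$ and for slopes in a compact subset of $I$,
\begin{align}
\log Z_n(L,m')&\le-NL\,\sigma(m'/L)+CN,\label{upper_Z}\\
\log Z_n(n,m)&\ge-Nn\,\sigma(m/n)-C\log n.\label{lower_Z}
\end{align}
\end{lemma}
\begin{proof}
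Let $\Pi$ be the union of the $d$ coordinate hyperplanes through the origin of the torus. It contains at most $CN$ edges. By Lemma~\ref{apriori_lem}(a), the gradient of $f$ on $\Pi$ has entropy at most $CN$. So it takes some value $\xi$ with probability at least $e^{-CN}$.

Consider a covering torus of degree $D$. The configurations on it whose gradient on the preimage of $\Pi$ is the lift of $\xi$ have total weight at least $(e^{-CN}Z_n(L,m'))^D$, because the $D$ boxes cut out by this preimage are filled independently. Taking cubic covers of side $knL$ and letting $k\to\infty$ gives \eqref{upper_Z}.

The second bound is a case of Ruozzi's inequality for covers \cite{R}, and we include the short argument. Let $Z$ be the partition function of a torus with sides at most $2n$. Let $\hat Z$ be that of its double cover in one direction, with the same slope. A configuration on the cover is a pair $(g,g')$ of functions on the original torus, taken modulo a common constant. Its energy is $\HH(g)+\HH(g')$, except that the edges across one hyperplane join $g$ to $g'$.

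Its weight is thus given by \eqref{swap_eq}, with $1_{s_v\ne s_w}$ in place of $1_{s_v=s_w}$ on those edges. This only makes the linear systems inhomogeneous. So, for each given maximum and minimum, the total weight is at most that of the corresponding pairs with energy $\HH(g)+\HH(g')$. By Lemma~\ref{apriori_lem}(a), at least half of $\hat Z$ comes from pairs with $|g(0)-g'(0)|\le Cn$, and this condition depends only on the maximum and minimum. Hence $\hat Z\le CnZ^2$.

Doubling in each of the $d$ directions gives
\[
\log Z_{2n}(2n,2m)\le2^d\log Z_n(n,m)+C\log n .
\]
Divide by $(2n)^d$ and iterate to obtain \eqref{lower_Z}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tension_thm}]
Fix a small $\delta>0$, and let $\rho,T,K$ and $\eta$ be as in Section~\ref{exchange_sec}. Take independent copies $f$ and $f'$. Choose the marks as before, but place the stacks $A_i$ in $f$ and the stacks $B_i$ in $f'$, and omit $o$. Now call $i$ active if $A_i$ and $B_i$ are compatible, avoid layer $0$, and share no layer with the other stacks of their own copies.

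As before, $A_1$ and $B_1$ are regular and of the same type with probability at least $0.8\rho$. Using the two-copy statement in part 2 of Theorem~\ref{layer_thm}, we obtain $\E M\ge cK\rho$. Fix marks for which this bound holds conditionally. Since $M\le K$, we have $M\ge cK\rho$ with probability at least $c\rho$.

By Lemma~\ref{apriori_lem} and \eqref{logconcave_eq}, outside an event of probability $1/n$ all gradients along the column $\{0\}\times\Z_n$ are at most $\log^2n$ in absolute value, in both copies. In that case every displacement is at most $\sqrt n$ in absolute value. Thus, with probability at least $c\rho$, there are at least $cK\rho$ active indices whose displacements have the same sign and satisfy $\eta\le|\Delta_i|\le\sqrt n$. Put
\[
s:=c\,\eta K\rho/n
\]
with this constant $c$. Then $s\to0$, and by \eqref{eta_eq},
\[
s\ge n^{-\gamma},\qquad\text{where }\gamma:=(2\tau+5)\delta .
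\]
We take $\delta$ so small that $\gamma<\frac12$. We may then choose, by a fixed rule, a set of active indices with $sn\le|\sum_i\Delta_i|\le2sn$.

Perform the corresponding interchanges. The outcome is a pair of configurations with the same total energy. They live on tori of lengths $n+Q$ and $n-Q$, and gain $m+P$ and $m-P$ respectively, where
\begin{equation}\label{PQ_eq}
|Q|\le KT\le n/32,\qquad sn\le|P-\theta_nQ|\le2sn .
\end{equation}
The original pair is determined by the outcome and the chosen set of indices. There are at most $2^K$ such sets and at most $Cn^2$ possible pairs $(P,Q)$. Hence, for some $(P,Q)$ satisfying \eqref{PQ_eq},
\[
Z_n(n+Q,m+P)\,Z_n(n-Q,m-P)\ge e^{-n}Z_n(n,m)^2 .
\]

Put $\theta_\pm:=(m\pm P)/(n\pm Q)$. These slopes lie on opposite sides of $\theta_n$, at distances between $s/2$ and $4s$. Their average with weights $(n\pm Q)/2n$ is $\theta_n$. Lemma~\ref{finite_size_lem} gives
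\[
(n+Q)\,\sigma(\theta_+)+(n-Q)\,\sigma(\theta_-)-2n\,\sigma(\theta_n)\le C .
\]
Subtract from $\sigma$ a supporting line at $\theta_n$. The resulting convex function is non-negative, vanishes at $\theta_n$, and is at most $C/n$ at $\theta_\pm$. Its derivative is therefore at most $C/(ns)$ in absolute value within distance $s/4$ of $\theta_n$. Since $|\theta-\theta_n|\le1/n$, we conclude that
\[
\sigma'\big(\theta+\tfrac15n^{-\gamma}\big)-\sigma'\big(\theta-\tfrac15n^{-\gamma}\big)\le Cn^{\gamma-1}
\]
for all large even $n$. As $\gamma$ is arbitrarily small and $\sigma'$ is monotone, this proves the first assertion.

In particular, the measure $d\sigma'$ has density zero with respect to Lebesgue measure at every Diophantine point. By the standard covering argument, it gives no mass to the set of these points.
\end{proof}

\section{Open Questions}\label{open_sec}

\begin{enumerate}
\item Precise order: For badly approximable $\theta$, the proof suggests independent displacements of order $1/\log n$, occurring once in about $\log n$ layers. Is the variance of order $n/\log^3n$? Does $\tilde f$, suitably rescaled, converge to a Brownian bridge in the last coordinate?

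\item Uniform models: Do Theorems~\ref{main_thm} and~\ref{tension_thm} hold for uniformly random homomorphisms and Lipschitz functions on $\Z_n^d$ in high dimensions? The main missing ingredient is a version of Theorem~\ref{layer_thm}, that is, a sloped analogue of the level set theorem of \cite{P}.

\item The staircase: Is the measure $d\sigma'$ carried by the rational numbers alone?

\item Other slopes and temperatures: Our argument needs rigid layers. For which slopes and temperatures is the height function on the torus flat when $d\ge3$? Is it flat when the coordinates of the slope are rationally independent?
\end{enumerate}

\end{document}
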